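\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,tikz-cd,hyperref}

\newtheorem{theoremintro}{Theorem}
\renewcommand*{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\Sigma^\infty_+}
\DeclareMathOperator{\Cell}{Cell}
\DeclareMathOperator{\Pres}{Pres}
\DeclareMathOperator{\Wh}{Wh}
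\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Att}{Att}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\title{Moduli spaces of cell structures and algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19D10, 57Q10, 18N60, 16E45}

\begin{document}

\begin{abstract}
We compute the moduli space of finite cell structures on an object $X$ of an $\infty$-category with finite colimits. Its points are presentations of $X$ by successive cell attachments, and its paths are handle slides, exchanges of independent cells, and births and deaths of cancelling pairs. We show that it is the space of lifts of the Euler characteristic of $X$ along an assembly map to the algebraic $K$-theory of retractive objects over $X$. No connectivity hypothesis is needed. For spaces, this proves a form of an unpublished theorem of Igusa and Waldhausen. It also extends parametrized simple homotopy theory to dg algebras, ring spectra, $G$-spaces and $\infty$-categories. For instance, the higher rational homotopy groups of the space of presentations of a dg algebra $A$ are the rational $K$-groups of $A\otimes A^{\mathrm{op}}$, shifted by one.
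\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cell structures on spaces}
A \emph{finite cell structure} on a space $X$ is a recipe for building $X$ by attaching finitely many cells. Such a recipe is far from unique: one may deform the attaching maps, and one may add two cells that cancel each other. Whitehead \cite{Whi} determined how many recipes remain once these moves are allowed.

\begin{theorem}[Whitehead]
Let $X$ be a connected finite CW complex. The set of finite CW complexes equipped with a homotopy equivalence to $X$, modulo expansions and collapses, is a torsor under the Whitehead group of $\pi_1X$.
\end{theorem}

If the moves are regarded as paths, this set becomes $\pi_0$ of a space. The study of such spaces was begun by Hatcher \cite{Hat}. For polyhedra and simple maps, the answer is expressed in terms of Waldhausen's $A(X)$ in \cite{WJR}.

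Morse theory leads to a different space, whose points are cell complexes and whose paths are handle slides, births and deaths. Igusa and Waldhausen \cite{IW} used it to model the map $Q(X_+)\to A(X)$. Their manuscript was never published, and we know it through the account in \cite[Section 4.1]{Ohr}. Igusa and Klein proved a linear analogue, in which based acyclic complexes over a ring $\Lambda$ form the fibre of a map $Q(BG_+)\to K(\Lambda)$. It is the foundation of higher Franz--Reidemeister torsion \cite{IK,Igu}.

\begin{remark}\label{rem:methods}
These results rest on features of their settings. Whitehead's proof uses the Hurewicz theorem to trade all cells into two adjacent dimensions. The proof in \cite{WJR} uses the geometry of simplicial sets, and the one in \cite{IK} uses matrices.
\end{remark}

\subsection{Cell structures in other homotopy theories}
Many other objects are handed to us by finite presentations. Examples are semifree dg algebras, cell algebras over an operad, $G$-CW complexes, and $\infty$-categories given by generators and relations. Often the object is intrinsic while its presentation depends on auxiliary choices, as happens for the dg algebra of a Legendrian knot \cite{Che}. A family of choices should then give a family of presentations.

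\begin{question}\label{q:main}
Let $X$ be an object of an $\infty$-category with a notion of cell. What is the homotopy type of the space of finite cell structures on $X$? When does a family of objects admit a family of cell structures?
\end{question}

The existence of a single cell structure, and the classification up to moves, have been studied in several settings. See \cite{Luc} for $G$-spaces, \cite{Bau} for an axiomatic treatment, \cite{Waa} for stratified spaces, and \cite{Efi} for existence in the case of dg categories. These results concern only the set of path components. As far as we know, the higher homotopy groups have been determined only for spaces and in linear settings. The following examples show why the methods of Remark \ref{rem:methods} do not carry over.

\begin{example}
The map $\Q[x]\to\Q[x,x^{-1}]$ of commutative dg algebras attaches two cells. Its cotangent complex vanishes, but it is not an equivalence. So the linearization of a cell complex does not detect equivalences. If cells of negative degree are allowed, there is also no connectivity to induct on.
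\end{example}

\begin{example}
In the ordinary category of finite sets, a $0$-cell adds an element, a $1$-cell identifies two elements, and higher cells do nothing. Suspension is zero on pointed sets, so no linear information survives at all. Nevertheless the space of cell structures on a set $X$ is not contractible. We will see that it is $Q(X_+)$.
\end{example}

\subsection{Main results}
We answer Question \ref{q:main} in general. A \emph{cellular $\infty$-category} is an $\infty$-category $\C$ with finite colimits, together with a graded space $E$ of maps $S_e\to D_e$ called cells. We require that the codiagonal of an $n$-cell be an $(n+1)$-cell, and that every object be built from finitely many cells. The model case is that of finite spaces and the maps $S^{n-1}\to *$.

For $X$ in $\C$, we define the \emph{space of cell structures} $\Cell(X)$ in Section \ref{sec:moduli}. We start from the space of presentations $\varnothing=X_0\to\dots\to X_m\simeq X$. We identify the different orders in which independent cells can be attached, and we take homotopy orbits for the operation of adding cancelling pairs. The definition does not mention $K$-theory.

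On the other side, let $K(X)$ be the algebraic $K$-theory of the $\infty$-category of objects over and under $X$. The object $X\sqcup X$ defines the \emph{Euler characteristic} $\chi(X)$. Let $E_0(X)$ be the space of $0$-cells $e$ equipped with a map $D_e\to X$. Attaching such a cell to $X$ defines an \emph{assembly map} $c\colon\Sp E_0(X)\to K(X)$, whose cofibre we denote by $\Wh(X)$.

\begin{theoremintro}\label{thm:A}
Let $X$ be an object of a cellular $\infty$-category. There is a pullback square
\[
\begin{tikzcd}
\Cell(X)\arrow[r]\arrow[d] & Q(E_0(X)_+)\arrow[d,"c"]\\
\{*\}\arrow[r,"\chi(X)"] & \Omega^\infty K(X),
\end{tikzcd}
\]
natural with respect to equivalences in $X$ and with respect to cellular functors. In particular, $\Cell(X)$ is a torsor under $\Omega^{\infty+1}\Wh(X)$.
\end{theoremintro}

By naturality, a family of objects admits a family of cell structures if and only if its parametrized Euler characteristic lifts along $c$.

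The main input is a description of $K$-theory in terms of cell attachments. Let $N(\C)$ be the simplicial space whose vertices are the objects of $\C$, whose edges attach finitely many cells at once, and whose higher simplices attach them in stages.

\begin{theoremintro}\label{thm:B}
Let $(\PP,E)$ be a pointed cellular $\infty$-category. There is a natural equivalence of infinite loop spaces
\[
|N(\PP)|\simeq\Omega^\infty\cofib\big(\Sp E\longrightarrow K(\PP)\big),
\]
where the map sends $e$ to the class of $D_e/S_e$.
\end{theoremintro}

\subsection{Ideas behind the proof}
There are three steps.
\begin{enumerate}
\item A cell can be traded for its codiagonal. This shows that $|N(\C_{B/})|$ does not depend on $B$. It also shows that the space of cell structures on a map $B\to X$ does not change when one cell is attached to $B$.
\item By Quillen's Theorem B, the space $\Cell(X)$ is then a fibre of a map to $|N(\C_{/X})|$, whose source is generated by the cancelling pairs.
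\item The construction $|N(-)|$ satisfies an additivity theorem. Hence it is delooped by the $S_\bullet$-construction, and exchanging the two simplicial directions gives Theorem \ref{thm:B}.
\end{enumerate}
The exchange in the last step is a device of Waldhausen \cite{Wal}. The idea of organizing cell complexes by their cancelling pairs is taken from \cite{IW,IK}. The first step replaces the Hurewicz theorem and treats one cell at a time.

\subsection{Applications}
For spaces, Theorem \ref{thm:A} combines with \cite{WJR} and \cite{DWW} as follows.

\begin{theoremintro}\label{thm:C}
\leavevmode
\begin{enumerate}
\item If $M$ is a compact smooth manifold, then $\Cell(M)$ is equivalent to the stable smooth $h$-cobordism space of $M$.
\item A fibration with homotopy finite fibres over a finite complex admits a fibrewise cell structure if and only if it is fibre homotopy equivalent to a bundle of compact smooth manifolds with boundary.
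\end{enumerate}
\end{theoremintro}

Now let $\Lambda$ be an $\mathbb E_\infty$-ring, for instance an ordinary commutative ring. Let $A$ be a finite cell $\mathbb E_1$- or $\mathbb E_\infty$-algebra over $\Lambda$, with cells of arbitrary integer degrees. Put $U_A=A\otimes_\Lambda A^{\mathrm{op}}$ in the first case and $U_A=A$ in the second. Let $K^{\mathrm{fr}}(U_A)$ be the $K$-theory of finite cell $U_A$-modules.

\begin{theoremintro}\label{thm:D}
The space $\Cell(A)$ is a torsor under $\Omega^\infty\fib(\mathbb S\to K^{\mathrm{fr}}(U_A))$. In particular,
\[
\pi_i\Cell(A)\otimes\Q\cong K_{i+1}(U_A)\otimes\Q\qquad\text{for all } i\geq1 .
\]
\end{theoremintro}

For example, the space of cell structures on the dg algebra $\Z$ is simply connected, but its second homotopy group is $\Z/2$. On the other hand, in characteristic zero every family of cell structures on a polynomial ring deforms to a linear one. See Corollaries \ref{cor:Z} and \ref{cor:poly}.

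\begin{remark}
For spaces and for modules, the homotopy types that we find are those of \cite{IW} and \cite{IK}, and we claim only a new proof in a new model. We do not construct a comparison with the point-set models used there. Likewise, our presentations of algebras are homotopy coherent, and we do not compare them with strict differentials on free graded algebras.
\end{remark}

\subsection*{Conventions}
\begin{itemize}
\item Limits and colimits are $\infty$-categorical. We write $\C^\simeq$ for the space of objects of $\C$, and $\varnothing$ for an initial object.
\item We regard $\C$ as the simplicial space $[q]\mapsto\Map([q],\C)$, and call its simplices \emph{chains}. The colimit of a simplicial space $N$ is denoted by $|N|$. The facts that we use about simplicial spaces are collected in Appendix \ref{app}.
\item We write $\Sym(Y)=\coprod_n (Y^n)_{h\Sigma_n}$ for the free commutative monoid on a space. Its points are \emph{finite families} in $Y$. We write $\Sym_*$ for the free commutative monoid on a pointed space, so that $\Sym_*(Y_+)=\Sym(Y)$. By the Barratt--Priddy--Quillen theorem \cite{Seg}, $\Sym_*(Y)\simeq\Omega^\infty\Sigma^\infty Y$ if $Y$ is connected.
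\item If $R$ is a commutative monoid, $BR$ is the symmetric monoidal $\infty$-category with one object and endomorphisms $R$.
\item If $\PP$ is pointed and has finite colimits, $K(\PP)$ is the connective spectrum with underlying space $\Omega|S_\bullet\PP^\simeq|$. All maps count as cofibrations, and we do not split idempotents.
\end{itemize}

\section{Cellular \texorpdfstring{$\infty$}{infinity}-categories}

This section introduces our setting, gives examples, and defines the $K$-theoretic side of Theorem \ref{thm:A}.

\subsection{Cells and finite maps}

\begin{definition}[Cell datum]
A \emph{cell datum} $(\C,E)$ is an $\infty$-category $\C$ with finite colimits, together with a map of spaces
\[
E\longrightarrow\Fun([1],\C)^\simeq,\qquad e\longmapsto(i_e\colon S_e\to D_e).
\]
A \emph{cell attachment} is a pushout of some $i_e$. A map is \emph{finite} if it is an equivalence or a finite composite of cell attachments. An object $Z$ is \emph{finite} if $\varnothing\to Z$ is.
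\end{definition}

\begin{definition}[Cellular $\infty$-category]
A \emph{grading} of a cell datum consists of:
\begin{enumerate}
\item a decomposition $E=\coprod_{n\in I}E_n$, where $I=\mathbb N$ or $I=\Z$;
\item equivalences $\nabla\colon E_n\to E_{n+1}$;
\item an identification, natural in $e$, of $i_{\nabla e}$ with the codiagonal $D_e\sqcup_{S_e}D_e\to D_e$.
\end{enumerate}
A \emph{cellular $\infty$-category} is a graded cell datum such that $\C$ is small and every object is finite. A \emph{cellular functor} is a functor preserving finite colimits, together with a map between the spaces of cells that is compatible with all of this structure.
\end{definition}

\begin{lemma}\label{lem:finite}
In a graded cell datum, the following hold.
\begin{enumerate}
\item The codiagonal of a cell attachment is a cell attachment.
\item Every map between finite objects is finite.
\item The finite objects are closed under finite colimits.
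\end{enumerate}
\end{lemma}

\begin{proof}
The codiagonal of a pushout of $i_e$ is a pushout of $i_{\nabla e}$, which gives (1).

Let $u\colon Z\to Z'$ be a cell attachment and let $g\colon Z'\to W$ be such that $gu$ is finite. Then $g$ factors as
\[
Z'\longrightarrow Z'\sqcup_ZW\longrightarrow W .
\]
The first map is a pushout of $gu$ and the second is a pushout of the codiagonal of $u$. So $g$ is finite. Induction on the cells of the source now gives (2).

By (2), a pushout of finite objects receives a finite map from a finite object. This gives (3).
\end{proof}

Hence, if all the $S_e$ are finite, the finite objects form a cellular $\infty$-category as soon as they form a small one.

Slices of a cellular $\infty$-category are again cellular. For $\C_{B/}$ we keep the space $E$ and use the maps $B\sqcup S_e\to B\sqcup D_e$. Every object is finite by Lemma \ref{lem:finite}(2). For $\C_{/X}$ we use the space $E(X)$ of pairs $(e,\ D_e\to X)$. Since $D_{\nabla e}\simeq D_e$, it inherits a grading $E(X)=\coprod_nE_n(X)$.

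\subsection{Examples}
In each case we pass to the finite objects.

\begin{example}[Spaces]
Take $I=\mathbb N$ and one $n$-cell $S^{n-1}\to *$ for each $n$. Then $E_0(X)=X$.
\end{example}

\begin{example}[$G$-spaces]
Let $G$ be a finite group. Let each $E_n$ be the groupoid of transitive $G$-sets $O$, with cells $O\times S^{n-1}\to O$. Then $E_0(X)=\coprod_{(H)}(X^H)_{hW_GH}$, where $H$ runs over the conjugacy classes of subgroups and $W_GH$ is the Weyl group.
\end{example}

\begin{example}[Modules and algebras]\label{ex:alg}
Take $I=\Z$. In $\Lambda$-modules, use one $n$-cell $\Sigma^{n-1}\Lambda\to0$ for each $n$. In $\mathbb E_1$- or $\mathbb E_\infty$-algebras, use its image $\Free(\Sigma^{n-1}\Lambda)\to\Lambda$ under the free algebra functor. Attaching this cell adjoins a generator of degree $n$ with prescribed boundary. In these cases $E_0(X)$ is a point.
\end{example}

\begin{example}[$\infty$-categories]
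Take as $0$-cells the functors $\varnothing\to[0]$ and $[0]\sqcup[0]\to[1]$, and as $n$-cells their $n$-fold iterated codiagonals. Then $E_0(X)=X^\simeq\sqcup\Fun([1],X)^\simeq$.
\end{example}

\subsection{The Whitehead spectrum}
For $X$ in a cellular $\infty$-category $\C$, let $\C_{X//X}=(\C_{/X})_{X/}$. It is a pointed cellular $\infty$-category whose space of cells is $E(X)$. The cofibre of the cell $(e,\ D_e\to X)$ is the object $X\sqcup_{S_e}D_e$.

\begin{definition}[Whitehead spectrum]
We put $K(X)=K(\C_{X//X})$, and we let $\chi(X)\in\Omega^\infty K(X)$ be the class of $X\sqcup X$. The \emph{assembly map} $c\colon\Sp E_0(X)\to K(X)$ sends a $0$-cell to its cofibre. We put $\Wh(X)=\cofib(c)$.
\end{definition}

\section{The space of cell structures}\label{sec:moduli}

We now construct $\Cell(X)$. We first assemble all cell attachments into a simplicial space, so that presentations become morphisms in the $\infty$-category that it generates.

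\subsection{The simplicial space of cell attachments}
Let $(\C,E)$ be a cell datum and let $A\colon[q]\to\C$ be a chain. A \emph{cell in $A$} is a triple $(e,\tau,\varphi)$. Here $e\in E$, the map $\tau\colon[q]\to[1]$ is monotone and surjective, and $\varphi\colon i_e\circ\tau\to A$ is a natural transformation. The \emph{time} of the cell is the least $t\in\{1,\dots,q\}$ with $\tau(t)=1$. We write $\Att(A)$ for the space of cells in $A$.

If constant maps $\tau$ are also allowed, these triples form a presheaf on the $\infty$-category of chains in $\C$. The triples with $\tau$ constant form a subpresheaf, which is objectwise a union of components. The quotient is a pointed presheaf $A\mapsto\Att(A)_+$. Applying $\Sym_*$, we obtain a presheaf $A\mapsto\Sym(\Att(A))$. Restriction along $\theta\colon[p]\to[q]$ restricts each cell of a family, and discards those for which $\tau\theta$ is constant.

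We say that a finite family $(e_s,\tau_s,\varphi_s)_s$ \emph{presents} $A$ if the transformation
\[
\coprod_s i_{e_s}\circ\tau_s\longrightarrow A
\]
is cocartesian, meaning that all its naturality squares are pushouts. This condition is unaffected by a constant summand in the source, so it is stable under restriction.

\begin{definition}
The simplicial space $N(\C)=N(\C,E)$ has as its $q$-simplices the chains $[q]\to\C$ equipped with a presenting family. We write $\NN(\C)$ for the $\infty$-category that it generates.
\end{definition}

A cocartesian transformation with given source is determined by its component at $0$, and this component is arbitrary. Therefore
\begin{equation}\label{eq:Nq}
N_q(\C)\simeq\Sym(E)^q\times_{\C^\simeq}\Fun([1],\C)^\simeq ,
\end{equation}
where the two maps to $\C^\simeq$ take the coproduct of the $S_e$ and the source. In words, a $q$-simplex is an object $A_0$ with finitely many cells attached to it, each of which is assigned a time. The object $A_j$ contains the cells of time at most $j$.

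A \emph{map of cell data} $(\C,E)\to(\C',E')$ consists of a functor preserving finite colimits and a pointed map $E_+\to E'_+$. These are required to be compatible with the pointed maps to the spaces of arrows, where the base point goes to $\varnothing\to\varnothing$. The construction $N$ is functorial for such maps, cells sent to the base point being discarded. The equivalence \eqref{eq:Nq} is natural.

Let $S^1_\bullet=\Delta^1/\partial\Delta^1$, so that $S^1_q=\{1,\dots,q\}_+$. Remembering only $e$ and $\tau$ gives a natural map
\begin{equation}\label{eq:type}
N(\C)\longrightarrow\Sym_*(S^1_\bullet\wedge E_+).
\end{equation}
Its target is the nerve of $B\Sym(E)$, with realization $\Omega^\infty\Sigma\Sp E$.

\subsection{Coproducts and change of base}
Cell data form a pointed $\infty$-category with finite coproducts. The coproduct of $(\C,E)$ and $(\C',E')$ is $(\C\times\C',E\sqcup E')$. So every cell datum extends canonically to a functor on finite pointed sets, whose values are its iterated coproducts. By \eqref{eq:Nq}, the functor $N$ takes finite coproducts to products.

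Hence $N(\C)$ is naturally a commutative monoid, and $\NN(\C)$ is symmetric monoidal. The product, written $\otimes$, takes the coproduct of two chains and the union of their families. The unit is $\varnothing$, and \eqref{eq:type} is a map of commutative monoids.

For an object $B$, put $N_B=N(\C_{B/})$ and $\NN_B=\NN(\C_{B/})$. The cells in a chain under $B$ are the cells in the underlying chain, so
\begin{equation}\label{eq:under}
N_B\simeq N(\C)\times_\C\C_{B/}.
\end{equation}
A map $u\colon B\to B'$ thus gives a forgetful map $u^*\colon N_{B'}\to N_B$. Pushout along $u$ is a map of cell data, and gives a map of commutative monoids $u_!\colon N_B\to N_{B'}$.

\begin{lemma}\label{lem:identities}
There are the following equivalences of maps of simplicial spaces.
\begin{enumerate}
\item $(vu)_!\simeq v_!u_!$ and $(vu)^*\simeq u^*v^*$.
\item $u^*Y\otimes W\simeq u^*(Y\otimes u_!W)$, as maps $N_{B'}\times N_B\to N_B$. In particular, $B'\otimes(-)\simeq u^*u_!$.
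\item $u_!u^*\simeq j_1^*\,j_{2!}$, where $j_1,j_2\colon B'\to B'\sqcup_BB'$ are the two inclusions.
\end{enumerate}
\end{lemma}

\begin{proof}
A transformation of chains $A\to A'$ induces a map $\Att(A)\to\Att(A')$ by composition, functorially in the transformation and in $[q]$. Each map in the statement replaces the given chains by a colimit, and carries their cells along the canonical maps into this colimit. In each case both sides give the same colimit with the same canonical maps. For (2) it is $Y\sqcup_BW$, and for (3) it is $B'\sqcup_BY$.
\end{proof}

\subsection{Presentations and elementary expansions}\label{sec:def}
Let $\C$ be cellular and let $X$ be an object. Put $\D=\C_{/X}$. In this subsection, $N_B$ and $\NN_B$ are formed in $\D$. Thus $\NN_\varnothing=\NN(\C_{/X})$ and $\NN_X=\NN(\C_{X//X})$.

\begin{definition}[Presentations]
The \emph{space of presentations} of $X$ is
\[
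\Pres(X)=\Map_{\NN_\varnothing}(\varnothing,X).
\]
\end{definition}

Theorem \ref{thm:necklace} makes this explicit. The space $\Pres(X)$ is glued from the spaces of sequences
\[
\varnothing=X_0\longrightarrow X_1\longrightarrow\dots\longrightarrow X_m\simeq X
\]
in which each step attaches a finite family of cells. Paths in these spaces deform the attaching maps, so they include handle slides. The gluing identifies a step in which several cells are attached together with the sequences in which they are attached one group after another.

Let $e$ be a cell of $\D$ and let $\varphi\colon D_e\to Z$ be a map in $\D$. We can attach $e$ to $Z$ along $\varphi\circ i_e$, and then attach $\nabla e$ along $\varphi\sqcup\id\colon D_e\sqcup_{S_e}D_e\to Z\sqcup_{S_e}D_e$. The result is canonically $Z$ again. These two edges compose to an endomorphism of the unit of $\NN_Z$,
\[
\varepsilon(e,\varphi)\colon Z\longrightarrow Z\sqcup_{S_e}D_e\longrightarrow Z,
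\]
which we call an \emph{elementary expansion}. It is natural in $(e,\varphi)$, and $v_!\,\varepsilon(e,\varphi)\simeq\varepsilon(e,v\varphi)$ for every $v\colon Z\to Z'$.

Since $X$ is terminal in $\D$, the pairs $(e,\varphi)$ for $Z=X$ form the space $E(X)$. The endomorphisms of the unit of $\NN_X$ form a commutative monoid. So the elementary expansions extend to a symmetric monoidal functor
\[
x_X\colon BR\longrightarrow\NN_X,\qquad\text{where } R=\Sym(E(X)).
\]
Let $t\colon\varnothing\to X$ be the unique map, and put $x=t^*x_X\colon BR\to\NN_\varnothing$. This is an action of $R$ on the object $X$, and hence on $\Pres(X)$.

\begin{definition}[Cell structures]
The \emph{space of cell structures} on $X$ is the space of homotopy orbits
\[
\Cell(X)=\Pres(X)_{hR}=\colim_{b\in BR}\Map_{\NN_\varnothing}(\varnothing,x(b)).
\]
A \emph{fibrewise cell structure} on a family $(X_y)_{y\in Y}$, indexed by a space $Y$, is a point of $\lim_{y\in Y}\Cell(X_y)$.
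\end{definition}

Passing to homotopy orbits adds a path from each presentation to each of its elementary expansions. More generally, it adds a $k$-cube for each family of $k$ expansions. The new cells are attached last, but they can be moved below any cells on which they do not depend. Replacing $\C$ by $\C_{B/}$ gives the space of cell structures on a map $B\to X$.

\section{Trading cells}

In this section we use the codiagonal of a cell twice: first to show that $|N_B|$ is independent of $B$, and then to exhibit $\Cell(X)$ as a homotopy fibre. If $u\colon B\to B'$ is the attachment of a given cell, we write $[u]$ for the corresponding edge of $N_B$. It goes from the unit $B$ to $B'$.

\subsection{Invariance under change of base}

\begin{proposition}\label{prop:basechange}
Let $\C$ be cellular. Then $|N(\C)|$ is connected. For every map $u\colon B\to B'$, the maps $|u_!|$ and $|u^*|$ are mutually inverse equivalences between $|N_B|$ and $|N_{B'}|$.
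\end{proposition}

\begin{proof}
Every object is joined to $\varnothing$ by a sequence of edges, so $|N(\C)|$ is connected.

By Lemmas \ref{lem:finite}(2) and \ref{lem:identities}(1), we may assume that $u$ is a cell attachment. Then $[u]\otimes(-)$ is a homotopy from the identity of $N_B$ to $B'\otimes(-)\simeq u^*u_!$. So $|u^*u_!|\simeq\id$.

The codiagonal $w\colon B'\sqcup_BB'\to B'$ is also a cell attachment, so $|w^*w_!|\simeq\id$ as well. Since $wj_1\simeq wj_2\simeq\id$, Lemma \ref{lem:identities} gives
\[
|u_!u^*|\simeq|j_1^*\,j_{2!}|\simeq|j_1^*\,w^*w_!\,j_{2!}|\simeq\id .\qedhere
\]
\end{proof}

\subsection{Cell structures as a homotopy fibre}
We return to the notation of Section \ref{sec:def}.

\begin{lemma}\label{lem:terminal}
For $u\colon B\to B'$ in $\D$ and $Y$ in $\NN_{B'}$, the map
\[
u^*\colon\Map_{\NN_{B'}}(Y,X)\longrightarrow\Map_{\NN_B}(u^*Y,X)
\]
is an equivalence.
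\end{lemma}

\begin{proof}
By \eqref{eq:under}, the map $N_{B'}\to N_B$ is pulled back from the left fibration $\D_{B'/}\to\D_{B/}$. So a necklace in $N_B$ has a contractible space of lifts with given initial vertex. There is no further condition at the final vertex, because the fibre over the terminal object $X$ is contractible. Now apply Theorem \ref{thm:necklace}.
\end{proof}

\begin{proposition}\label{prop:constant}
The functor
\[
\Phi\colon\NN_\varnothing^{\mathrm{op}}\longrightarrow\mathbf{Spc},\qquad\Phi(B)=\colim_{b\in BR}\Map_{\NN_\varnothing}(B,x(b)),
\]
takes every morphism to an equivalence.
\end{proposition}

\begin{proof}
Every morphism is a composite of edges. An edge with several cells is a composite of edges with one cell, as one sees by giving the cells distinct times. So it suffices to treat the attachment $u\colon B\to B'$ of one cell $e$. Let $\varphi\colon D_e\to B'$ be its characteristic map, and put $\varepsilon=\varepsilon(e,\varphi)$.

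\smallskip
\emph{Two ways to cancel the cell.} Let $B''=u_!B'=B'\sqcup_BB'$, regarded under $B'$ through $j_1$. The codiagonal $B''\to B'$ is the attachment of $\nabla e$ along
\[
\varphi\sqcup\varphi\colon D_e\sqcup_{S_e}D_e\longrightarrow B'' .
\]
It is also the attachment of $\nabla e$ along the composite of this map with the swap of $B''$. This gives two edges $w^+$ and $w^-$ from $B''$ to $B'$ in $N_{B'}$, and $\varepsilon=w^+\circ u_![u]$ by definition.

Using Lemma \ref{lem:identities}(2), define morphisms of $\NN_B$, natural in $Y\in\NN_{B'}$, by
\[
\kappa^\pm_Y\colon u^*Y\otimes B'\simeq u^*(Y\otimes B'')\xrightarrow{\ u^*(Y\otimes w^\pm)\ }u^*Y .
\]
The same lemma gives an equivalence, natural in $Y$,
\begin{equation}\label{eq:plus}
\kappa^+_Y\circ(u^*Y\otimes[u])\simeq u^*(Y\otimes\varepsilon).
\end{equation}
For $Y=B'$ we also have
\begin{equation}\label{eq:minus}
\kappa^-_{B'}\circ([u]\otimes B')\simeq u^*\varepsilon .
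\end{equation}
Indeed, the left side attaches $e$ as the first summand of $B''$ and then applies $w^-$. The swap of $B''$ carries this pair of edges to the pair that attaches $e$ as the second summand and then applies $w^+$.

\smallskip
\emph{Candidate inverses.} Consider the following functors of $Y\in\NN_{B'}$:
\[
M(Y)=\Map_{\NN_B}(B,u^*Y),\qquad M'(Y)=\Map_{\NN_B}(B',u^*Y).
\]
Precomposition with $[u]$ is a natural transformation $p\colon M'\to M$. Define $s^\pm\colon M\to M'$ by $s^\pm(f)=\kappa^\pm_Y\circ(f\otimes B')$. Since $\otimes$ is a bifunctor,
\[
(f\otimes B')\circ[u]\simeq(u^*Y\otimes[u])\circ f .
\]
Together with \eqref{eq:plus}, this gives an equivalence of natural transformations
\begin{equation}\label{eq:right}
p\,s^+\simeq M(-\otimes\varepsilon).
\end{equation}
Let $\iota\colon\Map_{\NN_{B'}}(B',-)\to M'$ be the transformation given by $u^*$. By \eqref{eq:minus}, both $s^-p\,\iota$ and $M'(-\otimes\varepsilon)\,\iota$ send $\id_{B'}$ to $u^*\varepsilon$. By the Yoneda lemma,
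\begin{equation}\label{eq:left}
s^-p\,\iota\simeq M'(-\otimes\varepsilon)\,\iota .
\end{equation}

\smallskip
\emph{Passage to homotopy orbits.} Let $v\colon B'\to X$ be the structure map. Restrict all these functors along $v^*x_X\colon BR\to\NN_{B'}$ and take colimits. By Lemma \ref{lem:terminal}, the map $\iota$ becomes an equivalence, and $p$ becomes $\Phi([u])$.

Let $r\in R$ be the generator given by $e$, so that $v_!\varepsilon\simeq x_X(r)$. As $x_X$ is monoidal, Lemma \ref{lem:identities}(2) gives
\[
v^*x_X(-)\otimes\varepsilon\simeq v^*\big(x_X(-)\otimes v_!\varepsilon\big)\simeq v^*x_X(-\otimes r).
\]
So the right sides of \eqref{eq:right} and \eqref{eq:left} involve only the natural endomorphism $-\otimes r$ of the identity functor of $BR$. A natural endomorphism of the identity of an indexing category induces the identity on every colimit, by naturality of the colimit cocone. Hence $\Phi([u])$ has a right inverse and a left inverse.
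\end{proof}

\begin{corollary}\label{cor:fibre}
The space $\Cell(X)$ is naturally the fibre of $|x|\colon|BR|\to|N(\C_{/X})|$ over the vertex $\varnothing$.
\end{corollary}

\begin{proof}
We have $\Cell(X)=\Phi(\varnothing)$. Apply Proposition \ref{prop:constant} and Lemma \ref{lem:B}(1).
\end{proof}

\section{The \texorpdfstring{$K$}{K}-theory of cell attachments}

We now prove Theorem \ref{thm:B}, by realizing a bisimplicial space in two ways, and we deduce Theorem \ref{thm:A}. Until Section \ref{sec:proofA}, $(\PP,E)$ is a pointed cellular $\infty$-category.

\subsection{Cells in filtered objects}
Recall that $S_m\PP$ is equivalent to the $\infty$-category of sequences $A^1\to\dots\to A^m$, and that the simplicial operators of $S_\bullet\PP$ preserve finite colimits.

For any pointed $\mathbf Q$ with finite colimits, the inclusion of the $1$-skeleton is a simplicial map $S^1_\bullet\wedge\mathbf Q^\simeq\to S_\bullet\mathbf Q^\simeq$. It sends $(l,A)$ to the sequence $0\to\dots\to0\to A=\dots=A$, with the first $A$ in position $l$. We apply this to $\mathbf Q=\Fun([1],\PP)$ and precompose with $E_+\to\mathbf Q^\simeq$. This makes
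\[
[m]\longmapsto(S_m\PP,\ E\times\{1,\dots,m\})
\]
into a simplicial cell datum. We call $l$ the \emph{level} of the cell $(e,l)$. Attaching this cell means attaching $e$ to $A^l$, and hence to all later stages.

We obtain a bisimplicial commutative monoid
\[
Y_{m,q}=N_q(S_m\PP,\ E\times\{1,\dots,m\}),
\]
with $Y_{0,\bullet}=*$, $Y_{1,\bullet}=N(\PP)$ and $Y_{\bullet,0}=S_\bullet\PP^\simeq$.

\subsection{Additivity}

\begin{proposition}\label{prop:add}
Taking successive quotients gives an equivalence $|Y_{m,\bullet}|\to|N(\PP)|^m$.
\end{proposition}

\begin{proof}
This is clear for $m\leq1$. For $m\geq2$, let $\pi\colon Y_{m,\bullet}\to Y_{m-1,\bullet}$ be the face map that forgets $A^m$ and the cells of level $m$. Let $\sigma$ be a $p$-simplex of $Y_{m-1,\bullet}$, and let $B\colon[p]\to\PP$ be its chain of last stages.

Let $F_\sigma$ be the pullback of $\pi$ along $\sigma\colon\Delta^p\to Y_{m-1,\bullet}$. A $q$-simplex of $F_\sigma$ consists of a map $\theta\colon[q]\to[p]$, a chain $C\colon[q]\to\PP$, a transformation $B\theta\to C$, and a finite family of cells in $C$, namely those of level $m$. Write $W=\coprod_si_{e_s}\circ\tau_s$ for the coproduct of these cells. The cells of lower level already present $B\theta$. So the condition on these data is that
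\begin{equation}\label{eq:relative}
B\theta\sqcup W\longrightarrow C\quad\text{is cocartesian.}
\end{equation}
In particular, the fibre of $F_\sigma\to\Delta^p$ over the vertex $j$ is $N(\PP_{B_j/})$.

Suppose that $\theta\leq\theta'$ pointwise. Replace $C$ by $C'=C\sqcup_{B\theta}B\theta'$ and carry the cells along. Then \eqref{eq:relative} holds for $(\theta',C')$. Indeed, for $i\leq j$ both $C'_j$ and the relevant pushout of $C'_i$ are
\[
C_i\sqcup_{B_{\theta(i)}\sqcup W_i}\big(B_{\theta'(j)}\sqcup W_j\big).
\]
Given $\lambda\colon[q]\to[1]$, we apply this to the map $\theta'$ that equals $\theta$ on $\lambda^{-1}(0)$ and $p$ on $\lambda^{-1}(1)$. The construction is natural in $[q]$. So it defines a homotopy $F_\sigma\times\Delta^1\to F_\sigma$ from the identity to a retraction onto the fibre over $p$.

On the fibre over $j$, this retraction is the change of base along $B_j\to B_p$. It is an equivalence on realizations by Proposition \ref{prop:basechange}. Therefore the inclusion of every vertex fibre into $F_\sigma$ is an equivalence on realizations. By two-out-of-three, the functor $\sigma\mapsto|F_\sigma|$ takes all morphisms to equivalences.

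By Lemma \ref{lem:B}(2), the fibre of $|\pi|$ over the zero object is $|N(\PP)|$, included through the sequences $0\to\dots\to0\to A$. The last quotient map restricts to the identity on this fibre. By induction $|Y_{m-1,\bullet}|\simeq|N(\PP)|^{m-1}$, and this space is connected. So $|Y_{m,\bullet}|\to|Y_{m-1,\bullet}|\times|N(\PP)|$ is an equivalence.
\end{proof}

\begin{corollary}\label{cor:deloop}
\leavevmode
\begin{enumerate}
\item The canonical map $|N(\PP)|\to\Omega|Y_{\bullet,\bullet}|$ is an equivalence.
\item The face maps $|Y_{2,\bullet}|\to|N(\PP)|$ satisfy $d_1\simeq d_2+d_0$, naturally in $\PP$.
\end{enumerate}
\end{corollary}

\begin{proof}
The simplicial space $[m]\mapsto|Y_{m,\bullet}|$ is a Segal monoid whose underlying space is connected. This gives (1) by \cite{Seg}. The equivalence $(d_2,d_0)$ of commutative monoids has the sum of the degeneracies $s_1$ and $s_0$ as its inverse. Since $d_1s_0\simeq d_1s_1\simeq\id$, we get (2).
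\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
We now realize in the other direction. Put $T_{m,q}=\Sym_*(S^1_m\wedge S^1_q\wedge E_+)$. The map \eqref{eq:type} gives a map $Y\to T$, and $T_{\bullet,0}$ is a point.

\begin{lemma}\label{lem:fixedq}
For each $q$, the sequence $|Y_{\bullet,0}|\to|Y_{\bullet,q}|\to|T_{\bullet,q}|$ is a split fibre sequence.
\end{lemma}

\begin{proof}
Let $\mathbf F$ be the free pointed $\infty$-category with finite coproducts on the space $E\times\{1,\dots,q\}$. Its objects are finite sets labelled by this space, and its morphisms are partially defined maps compatible with the labels. It is a Waldhausen $\infty$-category whose cofibrations are the inclusions of subsets. A subset has a unique complement, so $S_\bullet\mathbf F^\simeq\simeq T_{\bullet,q}$.

The assignment $e\mapsto S_e$ extends to an exact functor $\partial\colon\mathbf F\to\PP$. Let
\[
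\mathbf W=\mathbf F\times_\PP\Fun([1],\PP)
\]
be the Waldhausen $\infty$-category of pairs $(J,\ \partial J\to A)$. Its cofibrations are the maps whose image in $\mathbf F$ is a cofibration. The construction $S_\bullet(-)^\simeq$ preserves this pullback. So the natural equivalence \eqref{eq:Nq} identifies $Y_{\bullet,q}$ with $S_\bullet\mathbf W^\simeq$.

Under this identification, the sequence in the statement is induced by the functors $\PP\to\mathbf W\to\mathbf F$ given by $A\mapsto(\varnothing,\ 0\to A)$ and by the projection. There is a natural cofibre sequence in $\mathbf W$:
\[
(\varnothing,\ 0\to A)\rightarrowtail(J,\ \partial J\to A)\longrightarrow(J,\ \partial J\to0).
\]
The additivity theorem \cite{Wal,Bar} states that, for a cofibre sequence of exact functors, the middle one induces on $|S_\bullet(-)^\simeq|$ the sum of the maps induced by the outer ones. It follows that $(J,\ \partial J\to A)\mapsto(A,J)$ induces an equivalence
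\[
|S_\bullet\mathbf W^\simeq|\simeq|S_\bullet\PP^\simeq|\times|S_\bullet\mathbf F^\simeq| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The sequences of Lemma \ref{lem:fixedq} are natural in $[q]$, and they consist of connected commutative monoids. So they are cofibre sequences of connected spectra, and they remain so after realization in $q$.

Let $z$ be the connective spectrum of the connected commutative monoid $|N(\PP)|$. By Corollary \ref{cor:deloop}(1), desuspending once gives a cofibre sequence
\begin{equation}\label{eq:cofibre}
K(\PP)\longrightarrow z\longrightarrow\Sigma\Sp E .
\end{equation}
The first map takes the class of an object to the corresponding vertex of $N(\PP)$. The second map is induced by \eqref{eq:type}.

Attaching $e$ to the zero object is an edge from $0$ to $D_e/S_e$, natural in $e$. These edges form a nullhomotopy of the composite $\Sp E\to K(\PP)\to z$. They therefore define a map
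\[
\cofib(\Sp E\to K(\PP))\longrightarrow z
\]
under $K(\PP)$. The map \eqref{eq:type} takes the edge associated with $e$ to the canonical loop associated with $e$. So the induced map on quotients by $K(\PP)$ is the identity of $\Sigma\Sp E$, up to sign. By \eqref{eq:cofibre}, our map is an equivalence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{sec:proofA}
Let $\PP=\C_{X//X}$, with space of cells $E(X)$, and let $z$ be as above. The symmetric monoidal functor $x_X\colon BR\to\NN(\PP)$ induces a map of spectra
\[
\xi\colon\Sigma\Sp E(X)\longrightarrow z .
\]

\begin{lemma}\label{lem:wh}
There is a natural equivalence $\Wh(X)\simeq\cofib(\xi)$ under $K(X)$.
\end{lemma}

\begin{proof}
An elementary expansion consists of the two cells $e$ and $\nabla e$. So the composite of $\xi$ with $z\to\Sigma\Sp E(X)$ is the suspension of $1+\nabla$. Let $E'(X)$ be the complement of $E_0(X)$ in $E(X)$. By Theorem \ref{thm:B}, there is a cofibre sequence
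\[
\Wh(X)\longrightarrow z\longrightarrow\Sigma\Sp E'(X).
\]
We claim that the composite of $\xi$ with the second map is an equivalence. It is enough to show that
\[
(\text{inclusion},\ 1+\nabla)\colon\Sp E_0(X)\oplus\Sp E(X)\longrightarrow\Sp E(X)
\]
is an equivalence. The grading identifies $E(X)$ with $E_0(X)\times I$, and $\nabla$ with the shift. So this map is the tensor product of $\Sp E_0(X)$ with a map of sums of spheres. On homology, the latter is
\[
\Z\oplus\Z[I]\longrightarrow\Z[I],\qquad(a,f)\longmapsto a+(1+y)f,
\]
where $\Z[I]$ is $\Z[y]$ or $\Z[y^{\pm1}]$. This is an isomorphism, which proves the claim. Hence $\Wh(X)\to z\to\cofib(\xi)$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:basechange}, the map $t_!\colon|N(\C_{/X})|\to|N(\PP)|$ is an equivalence. It takes $\varnothing$ to $0$. So, by Corollary \ref{cor:fibre}, $\Cell(X)$ is the fibre over $0$ of
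\[
|t_!t^*|\circ\Omega^\infty\xi\colon|BR|\longrightarrow\Omega^\infty z .
\]

We compute $|t_!t^*|$. The functor $t_!t^*$ sends $Z\in\PP$ to $X\sqcup Z$, and there is a natural cofibre sequence in $\PP$:
\[
X\sqcup X\longrightarrow X\sqcup Z\longrightarrow Z .
\]
Regarding the cells of $Z$ as cells of level $2$, we obtain a map $N(\PP)\to Y_{2,\bullet}$. Its faces $d_2$, $d_1$ and $d_0$ are, respectively, the constant map at $X\sqcup X$, the map $t_!t^*$, and the identity. By Corollary \ref{cor:deloop}(2),
\[
|t_!t^*|\simeq\chi(X)+\id .
\]

Thus $\Cell(X)$ is the fibre of $\chi(X)+\Omega^\infty\xi$ over $0$. This is the space of paths from $\chi(X)$ to $0$ in $\Omega^\infty\cofib(\xi)$. By Lemma \ref{lem:wh}, it is the space of paths from $\chi(X)$ to $0$ in $\Omega^\infty\Wh(X)$. Since $\Wh(X)=\cofib(c)$, it is also the fibre of $\Omega^\infty c$ over $\chi(X)$. This gives the pullback square.

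The space $\Cell(X)$ is nonempty because $X$ is finite, so this path space is a torsor under $\Omega^{\infty+1}\Wh(X)$. Finally, every map and homotopy used in the identification was constructed functorially in $(\C,E,X)$. Choices of presentations were used only to check that certain of these maps are equivalences. So the square is natural.
\end{proof}

\section{Applications: spaces and algebras}

It remains to identify $K(X)$ and the assembly map in the cases of interest.

\subsection{Finite spaces}
Here $\C_{X//X}$ is the $\infty$-category of finite retractive spaces over $X$. So $K(X)$ is Waldhausen's $A(X)$, in its homotopy finite form. The assembly map sends a point $y\in X$ to the retractive space $X\sqcup\{y\}$. It is the usual map $\Sp X\to A(X)$, whose cofibre is $\Wh^{\mathrm{Diff}}(X)$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
The stable parametrized $h$-cobordism theorem \cite{WJR} states that the stable smooth $h$-cobordism space of $M$ is $\Omega^{\infty+1}\Wh^{\mathrm{Diff}}(M)$. So (1) follows from Theorem \ref{thm:A}.

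By the naturality in Theorem \ref{thm:A}, a fibration with fibres $X_y$ has a fibrewise cell structure if and only if the section $y\mapsto\chi(X_y)$ lifts from $\Omega^\infty A(X_y)$ to $Q(X_{y+})$. The smooth converse Riemann--Roch theorem of \cite[Part III]{DWW} states that such a lift exists if and only if the fibration is fibre homotopy equivalent to a bundle of compact smooth manifolds with boundary. This gives (2).
\end{proof}

\begin{remark}
For finite sets, suspension is the zero functor on $\C_{X//X}$. By additivity it also induces $-1$ on $K(X)$. So $K(X)=0$ and $\Cell(X)\simeq Q(X_+)$, as stated in the introduction.
\end{remark}

\subsection{Finite cell algebras}
We use the cells of Example \ref{ex:alg}.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\PP=\C_{A//A}$, and let $\mathrm{SW}(\PP)$ be the colimit of $\PP\to\PP\to\cdots$ along suspension. Suspension induces $-1$ on $K(\PP)$, and $K$-theory preserves filtered colimits. So $K(\PP)\simeq K(\mathrm{SW}(\PP))$.

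The $\infty$-category $\PP$ consists of compact objects, is closed under finite colimits, and contains the algebras obtained from $A$ by freely adjoining one generator. So $\operatorname{Ind}(\PP)$ is the $\infty$-category of all algebras over and under $A$. Its stabilization is the $\infty$-category of $U_A$-modules \cite[Section 7.3.4]{HA}, and $\mathrm{SW}(\PP)$ embeds in it fully faithfully \cite[Section C.1.1]{SAG}.

The cofibre of the $n$-cell is $A\sqcup\Free(\Sigma^n\Lambda)$. Its stabilization corepresents the functor $M\mapsto\Omega^{\infty+n}M$, so it is $\Sigma^nU_A$. Every object of $\PP$ is built from cells. Hence $\mathrm{SW}(\PP)$ is the stable subcategory generated by $U_A$.

It follows that $K(\PP)\simeq K^{\mathrm{fr}}(U_A)$, and that the assembly map is the map $\mathbb S\to K^{\mathrm{fr}}(U_A)$ classifying the free module of rank one. Theorem \ref{thm:A} now gives the first statement. The second follows because $K^{\mathrm{fr}}_i(U_A)=K_i(U_A)$ for $i\geq1$ by cofinality, and $\pi_i\mathbb S$ is finite for $i\geq1$.
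\end{proof}

\begin{corollary}\label{cor:Z}
Consider dg algebras over $\Z$.
\begin{enumerate}
\item The space $\Cell(\Z)$ is simply connected, and $\pi_2\Cell(\Z)\cong\Z/2$.
\item If a finite cell dg algebra $A$ admits a map to $\Z$, then $\pi_{4j}\Cell(A)\otimes\Q\neq0$ for every $j\geq1$.
\end{enumerate}
\end{corollary}

\begin{proof}
The map $\pi_i\mathbb S\to K_i(\Z)$ is an isomorphism for $i\leq2$, and for $i=3$ it is an injection $\Z/24\to\Z/48$ \cite[Chapter VI]{Wei}. This gives (1). In (2), the spectrum $K(\Z)$ is a retract of $K(U_A)$, and $K_{4j+1}(\Z)\otimes\Q\cong\Q$ by \cite{Bor}.
\end{proof}

\begin{corollary}\label{cor:poly}
Let $\Lambda$ be a nonzero regular noetherian $\Q$-algebra. The free commutative algebra functor induces an equivalence
\[
\Cell(\Lambda^n)\longrightarrow\Cell(\Lambda[x_1,\dots,x_n])
\]
from the cell structures on the free module to those on the polynomial algebra.
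\end{corollary}

\begin{proof}
The functor is cellular, and $E_0$ is a point on both sides. On $K$-theory it induces the extension of scalars
\[
K^{\mathrm{fr}}(\Lambda)\longrightarrow K^{\mathrm{fr}}(\Lambda[x_1,\dots,x_n]).
\]
This is the identity of $\Z$ on $\pi_0$, and an isomorphism on higher homotopy groups by Quillen's homotopy invariance theorem \cite{Qui}. We conclude by the naturality in Theorem \ref{thm:A}.
\end{proof}

\appendix
\section{Simplicial spaces and homotopy fibres}\label{app}

We record the general facts used above. The inclusion of $\infty$-categories into simplicial spaces has a left adjoint $L$, which preserves finite products \cite{Rez}. The classifying space of $LN$ is $|N|$. In particular, a map $N\times\Delta^1\to N'$ induces a natural transformation after applying $L$, and a homotopy after realization.

A \emph{necklace} is a simplicial set $\Delta^{n_1}\vee\dots\vee\Delta^{n_k}$ obtained by gluing the last vertex of each simplex to the first vertex of the next. Let $\mathrm{Nec}$ be the category of necklaces and maps preserving the two endpoints. The following theorem is due to Barkan and Steinebrunner \cite[Theorem A]{BS}, extending work of Dugger and Spivak \cite{DS}.

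\begin{theorem}\label{thm:necklace}
For vertices $a,b$ of a simplicial space $N$, there is a natural equivalence
\[
\Map_{LN}(a,b)\simeq\colim_{T\in\mathrm{Nec}^{\mathrm{op}}}\Map_{a,b}(T,N),
\]
where $\Map_{a,b}$ denotes the space of maps taking the endpoints to $a$ and $b$.
\end{theorem}

We also use two forms of Quillen's Theorem B \cite{Qui}.

\begin{lemma}\label{lem:B}
\leavevmode
\begin{enumerate}
\item Let $x\colon\mathbf J\to\mathbf I$ be a functor such that $\Phi(i)=\colim_{j}\Map(i,x(j))$ takes all morphisms of $\mathbf I$ to equivalences. Then the canonical map from $\Phi(i)$ to the fibre of $|x|$ over $i$ is an equivalence.
\item Let $\pi\colon N'\to N$ be a map of simplicial spaces. For a simplex $\sigma\colon\Delta^p\to N$, put $F_\sigma=\Delta^p\times_NN'$. If $\sigma\mapsto|F_\sigma|$ takes all morphisms to equivalences, then $|F_a|$ is the fibre of $|\pi|$ over each vertex $a$.
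\end{enumerate}
\end{lemma}

\begin{proof}
If a diagram of spaces takes all morphisms to equivalences, then its values are the fibres of the map from its colimit to the classifying space of the indexing category. This is descent for spaces \cite[Section 6.1.3]{HTT}. In (1), the colimit of $\Phi$ is $|\mathbf J|$, because a representable presheaf has contractible colimit. In (2), the colimit of the spaces $|F_\sigma|$ is $|N'|$, because $N$ is the colimit of its simplices and colimits are stable under pullback.
\end{proof}

\end{document}
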